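\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\title[Rigidity of the Fermi Sea]{Rigidity of the Fermi Sea: \\
Classifying Metals up to Quasi-Local Unitaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Remark}[Def]{Remark}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\QEDrem}{\ \hfill $\Diamond$}
\DeclareMathOperator{\sgn}{sgn}
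\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\begin{abstract}
Two states of a lattice system are said to lie in the same phase if they are related by a quasi-local unitary. We determine this relation for free-fermion metals with curved analytic Fermi surfaces in every dimension $d\geq 2$. The unitary may be interacting and need not have any symmetry, and arbitrary short-range correlated states may be added. A complete invariant is the Fermi surface, up to translating its components in momentum space, together with its bundle of Bloch waves. Any two equivalent metals are already related by a quadratic Hamiltonian. It is also shown that the number of long-range correlated tensor factors into which a metal can be decoupled is bounded independently of the length scale. For a single Fermi pocket the bound is one. Hence the exact branching renormalization group transformation which Swingle and McGreevy predicted for Fermi liquids does not exist for these metals.
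\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec1}
Since the early days of band theory, the ground state of a metal has been pictured as a \emph{Fermi sea}, in which the occupied Bloch waves are separated from the empty ones by a hypersurface in momentum space, the Fermi surface. Much later it was found that this state is unusually entangled. In $d$ dimensions, the entropy of a region of diameter~$L$ grows like $L^{d-1}\log L$ \cite{wolf, GK}. This is more than can be generated by Vidal's entanglement renormalization~\cite{vidal}, which builds up a state scale by scale with local unitaries.

Evenbly and Vidal proposed to account for the logarithm by letting the renormalization group \emph{branch} \cite{EV1, EV2}. In each step, a local unitary decouples the state into several independent states on a coarser lattice. The branches are thought of as patches of the Fermi surface~\cite{swingle}. Swingle and McGreevy formulated an exact version of this idea~\cite{SM1}. They call a system an \emph{$s$-source fixed point} if its ground state at size~$2L$ is obtained from $s$ copies of the ground state at size~$L$ and unentangled modes by a quasi-local unitary, that is, by a finite time evolution whose generator decays faster than any power. In~\cite{SM2} they predicted $s=2^{d-1}$ for Fermi liquids and left the construction of the unitary as an open problem.

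The closest rigorous result is due to Haegeman et al.~\cite{haegeman}, who constructed a branching circuit with error bounds for the half-filled square lattice. They observed that their errors are consistent with an exact quasi-local transformation. In that model the Fermi surface consists of straight lines, and the two-point function factorizes into one-dimensional ones. Numerical schemes exist for one-dimensional metals~\cite{WPP} and for Dirac points~\cite{WP}. To our knowledge, the case of a curved Fermi surface has remained open.

Behind this problem lies a more basic one. Quasi-local unitaries define what is meant by a quantum phase \cite{HW, CGW, BMNS}. The definition makes sense without a spectral gap~\cite{KSY}, but the known classifications concern gapped states. For metals there is a $K$-theoretic description of the stability of Fermi surfaces under deformations of the Hamiltonian~\cite{horava}. It does not tell us when two Fermi seas are related by a quasi-local unitary, because without a gap a deformation need not be implemented by such a unitary.

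The aim of this paper is to solve both problems for free-fermion metals with curved Fermi surfaces. The difficulty is that the unitary may be interacting and may break charge conservation and translation invariance. Thus it has no evident action on momenta. To explain how one is obtained, let $P$ and $P'$ be the projectors describing two Fermi seas. We expand the image of a field operator in Wick monomials and let $T$ be the coefficient of the linear term. The operator~$T$ has a rapidly decaying kernel and satisfies
\begin{equation} \label{PTTP}
P\,T = T\,P'
\end{equation}
exactly. It is in general not unitary. However, its failure to be unitary is produced by terms with at least two contractions. Since $P$ has a square summable kernel, these terms are summable and cannot contribute to a discontinuity in momentum space. It follows that $T$ induces a unitary map between the Bloch waves \emph{on} the two Fermi surfaces. This map preserves the direction of the Fermi velocity, and locality forces it to shift momenta by locally constant vectors.

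Our first main result is that the existence of such a map is necessary and sufficient for two metals to be equivalent (see Theorem~\ref{thmclass}). For a metal made of pockets, the invariants are the shapes of the pockets up to translation and the associated vector bundles. Our second main result is that a metal can be decoupled into only a bounded number of factors with long-range correlations, no matter how much the lattice is coarsened (see Theorem~\ref{thmbranch}). The factors are not assumed to be quasi-free, periodic or equal to each other. Both results concern exact transformations. They do not exclude approximate tensor networks whose range grows with the accuracy.

The paper is organized as follows. Section~\ref{sec2} fixes the setting. In Section~\ref{sec3} we construct the operator~$T$. In Section~\ref{sec4} we state the classification and show that the invariants are necessary. Their sufficiency is proved in Section~\ref{sec5} by an explicit unitary flow. Section~\ref{sec6} is devoted to branching. A stationary phase computation is postponed to Appendix~\ref{appA}.

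\section{Metals, Insulators and Local Isomorphisms} \label{sec2}
Throughout, $d\geq2$ and $\la x\ra=(1+|x|^2)^{1/2}$. A \emph{lattice system} is the $C^*$-algebra~$\A$ generated by self-adjoint elements $b_\mu$ with
\[ \{b_\mu,b_\nu\}=2\delta_{\mu\nu}\,,\qquad \mu,\nu\in\Z^d\times\{1,\dots,N\}\,. \]
A complex fermion counts as two generators. We write $x_\mu$ for the site of~$\mu$ and $\theta$ for the automorphism $b_\mu\mapsto-b_\mu$. All states are $\theta$-invariant, all isomorphisms intertwine~$\theta$, and all tensor products are graded.

The maps $\partial_\mu a=\frac12(b_\mu a-\theta(a)b_\mu)$ are anticommuting graded derivations of norm one with $\partial_\mu b_\nu=\delta_{\mu\nu}$. We call $a$ \emph{almost local} if all the norms
\[ \|a\|_{x,p}=\|a\|+\sum\nolimits_\mu\la x_\mu-x\ra^p\,\|\partial_\mu a\| \]
are finite. The contraction $a\mapsto a-b_\mu\partial_\mu a=\frac12(a+b_\mu\theta(a)b_\mu)$ removes the monomials containing~$b_\mu$. Applying it for all $\mu$ outside the ball of radius~$r$ around~$x$, we obtain a \emph{truncation} $a^{[r]}$ which is supported in this ball, has the same parity as~$a$, and satisfies
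\begin{equation} \label{trunc}
\|a^{[r]}\|\leq\|a\|\,,\qquad \|a-a^{[r]}\|\leq r^{-p}\,\|a\|_{x,p}\,.
\end{equation}

\begin{Def}
An isomorphism $\alpha$ of lattice systems is {\bf local} if for every~$p$,
\[ \sup\nolimits_\mu\|\alpha^{\pm1}(b_\mu)\|_{x_\mu,p}<\infty\,. \]
\end{Def}
\noindent This includes finite-depth circuits and quantum cellular automata. By the Lieb--Robinson bounds~\cite{NSY}, it also includes finite time evolutions with uniformly rapidly decaying interactions. We can estimate the graded commutator of $a$ and $\alpha^{-1}(b_\mu)$ by truncating both to disjoint balls. This gives
\begin{equation} \label{cont}
\|\alpha(a)\|_{x,p}\leq C_p\,\|a\|_{x,p+d+1}\,.
\end{equation}
In particular, compositions and tensor products of local isomorphisms are local.

\begin{Def} \label{defins}
A state $\phi$ is an {\bf insulator} if for every $K$ there are $C,p$ such that
\[ |\phi(ca)-\phi(c)\phi(a)|\leq C\,\la x-y\ra^{-K}\,\|c\|_{x,p}\,\|a\|_{y,p} \]
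for all sites $x,y$ and all almost local $c,a$. Two states $\omega,\omega'$ are {\bf equivalent} if there are insulators $\phi,\phi'$ and a local isomorphism $\alpha$ with $(\omega\otimes\phi)\circ\alpha=\omega'\otimes\phi'$.
\end{Def}
\noindent Product states are insulators. So are gapped ground states obeying the exponential clustering estimate of~\cite{HK}, whether or not they are topologically ordered.

We describe quasi-free states in Araki's formalism~\cite{araki}. Let $\HH=\ell^2(\Z^d,\C^N)$, let $\Sch\subset\HH$ consist of the rapidly decreasing sequences, and set $B(f)=\sum f_\mu b_\mu$. Every orthogonal projector with $P+\overline P=1$ defines a pure quasi-free state $\omega$ by
\[ \omega\big(B(f)^*B(g)\big)=2\,\la f,Pg\ra\,. \]
An operator $T$ is called \emph{summable} if $|T_{\mu\nu}|\leq\rho(x_\mu-x_\nu)$ with $\rho\in\ell^1(\Z^d)$, and \emph{local} if $\rho$ can be chosen rapidly decreasing. The \emph{Wick kernels} of an observable are
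\[ a_l(\mu_1,\dots,\mu_l)=\omega(\partial_{\mu_l}\cdots\partial_{\mu_1}a)\,. \]
They are antisymmetric and bounded by $\min_i\|\partial_{\mu_i}a\|$, hence rapidly decreasing if $a$ is almost local.

\begin{Lemma} \label{lemwick}
Let $X_1,\dots,X_m\subset\Z^d$ be finite and disjoint, and let $\omega_0$ be the product of the restrictions of~$\omega$ to these sets. Summing over all $x_\mu\in X_i$ and $x_\nu\in X_j$ with $i<j$, set
\[ D=\sum 2P_{\mu\nu}\,\partial_\nu\partial_\mu\,,\qquad \eta=\sum2\,|P_{\mu\nu}|\,. \]
Then $\|D\|\leq\eta$, and on observables supported in $\bigcup X_i$ we have $\omega=\omega_0\circ e^D$.
\end{Lemma}
\begin{proof}
Wick's theorem says that $\omega$ is the trace state composed with the exponential of $\sum_{\mu<\nu}2P_{\mu\nu}\partial_\nu\partial_\mu$. The summands commute, and the pairs within the same set produce~$\omega_0$.
\end{proof}

We will use two consequences. For $m=2$ and $c,a$ supported in $X_1,X_2$,
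\begin{equation} \label{wick2}
\omega(ca)=\sum_{l\geq0}\frac{\pm2^l}{l!}\,\big(c_l,P^{\otimes l}a_l\big)\,,
\end{equation}
where $(\cdot,\cdot)$ is the bilinear pairing. The signs depend only on~$l$ and are positive for $l\leq 1$, and the $l$-th term is bounded by $\eta^l\|c\|\|a\|/l!$. Next, suppose that $\eta\leq1$ and that $c^{(i)}$ is supported in~$X_i$, has a definite parity and has norm at most one. If $q$ of the $c^{(i)}$ are odd, then
\begin{equation} \label{wickm}
\Big|\omega(c^{(1)}\cdots c^{(m)})-\prod\nolimits_i\omega(c^{(i)})\Big|\leq2\eta\,,\qquad
\big|\omega(c^{(1)}\cdots c^{(m)})\big|\leq3\,\eta^{q/2}\,.
\end{equation}
The second bound holds because $\omega_0$ vanishes unless all factors are even. The first bound, together with~\eqref{trunc}, shows that $\omega$ is an insulator if $P$ is local.

We now define the class of states to be classified. We write $\hat f(k)=\sum e^{-ik\cdot x}f(x)$ for $k\in\T^d=\R^d/2\pi\Z^d$, and we include a factor $(2\pi)^{-d}$ in all volume and surface measures. The Heaviside function is denoted by~$\Theta$.

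\begin{Def} \label{defmetal}
A {\bf metal} is a translation invariant pure quasi-free state, with symbol~$P(k)$, together with the following data.
\begin{itemize}
\item[(a)] A non-empty closed real analytic manifold~$F$ of dimension $d-1$, an analytic immersion $\iota:F\to\T^d$ and a unit normal field $n:F\to S^{d-1}$. On no component of~$F$ does the Gauss curvature vanish identically. We fix $\delta>0$ so small that $k(z,t)=\iota(z)+t\,n(z)$ is a local diffeomorphism on $\NN=F\times(-\delta,\delta)$.
\item[(b)] A smooth family of non-zero orthogonal projectors $\Pi(z,t)$ on~$\C^N$ such that $P(k(z,t))\,\Pi(z,t)=\Theta(t)\,\Pi(z,t)$. Projectors at distinct points of~$\NN$ with the same momentum are mutually orthogonal. For $\chi\in C^\infty_0(-\delta,\delta)$ equal to one near zero, the function
\[ P_{\mathrm{reg}}(k)=P(k)-\sum\nolimits_{k(z,t)=k}\chi(t)\,\Theta(t)\,\Pi(z,t) \]
is smooth. Identities involving $P(k)$ are understood almost everywhere.
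\item[(c)] An analytic involution $z\mapsto\bar z$ of~$F$ with $\iota(\bar z)=-\iota(z)$, $n(\bar z)=n(z)$ and $\Pi(\bar z,-t)=\overline{\Pi(z,t)}$.
\end{itemize}
\end{Def}

The basic example is the ground state of a hopping Hamiltonian with an analytic Bloch matrix~$h(k)$ and Fermi energy zero. Suppose that near each point of $S=\{\det h=0\}$, the spectrum close to zero consists of one eigenvalue of constant multiplicity with non-zero gradient. In the particle-hole basis we have $P(k)=\Theta(h(k))\oplus\Theta(-\overline{h(-k)})$. We take $F=S\sqcup(-S)$, let $n$ be the direction of the Fermi velocity, and let $\Pi$ be the eigenprojector. The curvature condition holds for every \emph{pocket}, by which we mean a component that lifts to a compact embedded hypersurface in~$\R^d$. For $d=2$ it excludes only straight lines.

A tensor product of metals is a metal, with the disjoint union of the Fermi surfaces. Adding empty modes does not change~$F$. We can also regard each cube of side~$\ell$ as one site. The resulting \emph{blocked state} $\omega^{[\ell]}$ is a metal with the same $F$ and~$n$, but with $\iota$ replaced by $\ell\iota$. Indeed, a wave $e^{ik\cdot x}v$ becomes a wave of momentum $\ell k$ with polarization $(e^{ik\cdot r}v)_r$, where $r$ runs over the cube. Distinct momenta with the same value of~$\ell k$ give orthogonal polarizations.

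Let $E$ be the vector bundle over $F$ with fibers $E_z=\Ran\Pi(z,0)$, and set $\F=L^2(F,E)$. We define the restriction to the Fermi surface by
\[ \gamma:\Sch\to\F\,,\qquad (\gamma f)(z)=\Pi(z,0)\,\hat f(\iota(z))\,. \]
It intertwines complex conjugation with the map $\bar\psi(z)=\overline{\psi(\bar z)}$. Operators which commute with the conjugations are called \emph{real}. By~(b), the formula $\widehat{I\psi}(k)=\sum_{k(z,t)=k}\psi(z,t)$ defines an isometry $I:L^2(\NN,\Ran\Pi)\to\HH$, where $\NN$ carries the pulled back measure, and
\begin{equation} \label{Pdecomp}
P\,I=I\,\Theta(t)\,,\qquad P=I\,\chi(t)\Theta(t)\,I^*+P_{\mathrm{reg}}\,.
\end{equation}
Every smooth section of~$E$ has the form $\gamma f$, as one sees by extending it to~$\NN$ with compact support and applying~$I$. Since $P(k)$ is bounded and of bounded variation,
\begin{equation} \label{Pdecay}
\sum\nolimits_\nu|P_{\mu\nu}|^2\leq1\,,\qquad |P_{\mu\nu}|\leq C\,\la x_\mu-x_\nu\ra^{-1}\,.
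\end{equation}

\section{The One-Particle Part of a Local Isomorphism} \label{sec3}
Let $\tilde\omega=\omega\otimes\phi$ and $\tilde\omega'=\omega'\otimes\phi'$ be products of a metal and an insulator, and let $\alpha$ be a local isomorphism with $\tilde\omega\circ\alpha=\tilde\omega'$. In this section, Greek indices refer only to the generators of the metals. We define the \emph{one-particle part} $T(\alpha):\HH'\to\HH$ by
\begin{equation} \label{Tdef}
\boxed{\quad T(\alpha)_{\mu\nu}=\tilde\omega\big(\partial_\mu\,\alpha(b'_\nu)\big)=\tfrac12\,\tilde\omega\big(\{b_\mu,\alpha(b'_\nu)\}\big)\,.\quad}
\end{equation}
This operator is real and local. The definition also gives $T(\id)=1$ and $T(\alpha^{-1})=T(\alpha)^*$.

\begin{Prp} \label{prpT}
The operator $T(\alpha)$ satisfies~\eqref{PTTP}. If $\beta$ is a local isomorphism such that $\tilde\omega'\circ\beta$ is again the product of a metal and an insulator, then
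\[ P\,\big(T(\alpha\beta)-T(\alpha)\,T(\beta)\big)\quad\text{is summable.} \]
\end{Prp}
\begin{proof}
Let $\Omega$ be the GNS vector of~$\tilde\omega$. For all square summable $f$ and~$g$,
\[ 2\,\la g,T(\alpha)f\ra=\tilde\omega\big(\{B(g)^*,\alpha(B'(f))\}\big)\,. \]
If $Pg=g$, then $B(g)^*\Omega=0$. If $P'f=0$, then $\alpha(B'(f))\Omega=0$. Hence $PT(\alpha)(1-P')=0$. Complex conjugation gives $(1-P)T(\alpha)P'=0$, and \eqref{PTTP} follows.

Since $B((1-P)g)\Omega=0=B(Pg)^*\Omega$, we have $\tilde\omega(B(g)^*a)=\tilde\omega(\{B(Pg)^*,a\})$ for all~$g$ and~$a$. Therefore
\[ 2\,\big(PT(\alpha\beta)\big)_{\mu\nu}=\tilde\omega\big(b_\mu\:\alpha\beta(b''_\nu)\big)=\tilde\omega'\big(\alpha^{-1}(b_\mu)\:\beta(b''_\nu)\big)\,. \]
By Lemma~\ref{lemR} below, applied to $\tilde\omega'$, this matrix differs by a summable one from $2\,T(\alpha)P'T(\beta)=2\,PT(\alpha)T(\beta)$.
\end{proof}

\begin{Lemma} \label{lemR}
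There are $p$ and $\rho\in\ell^1(\Z^d)$ such that for all odd almost local $c$ and~$a$, the remainder
\[ R(c,a)=\tilde\omega(ca)-\sum\nolimits_{\mu,\nu}2P_{\mu\nu}\:\tilde\omega(\partial_\mu c)\:\tilde\omega(\partial_\nu a) \]
satisfies $|R(c,a)|\leq\rho(x-y)\,\|c\|_{x,p}\,\|a\|_{y,p}$.
\end{Lemma}
\begin{proof}
Assume first that $c$ and $a$ have norm at most one and are supported in the balls of radius $r\geq1$ around $x$ and~$y$. Let $\eta=\eta_r(x-y)$ be the sum of $2|P_{\mu\nu}|$ over these two balls. By the first bound in~\eqref{Pdecay} and the triangle inequality, $\|\eta_r\|_{\ell^2}\leq Cr^{2d}$.

If $\eta\geq1$, then $|R|\leq1+\eta\leq2\eta^2$. If $\eta<1$, the balls are disjoint, because $2P_{\mu\mu}=1$. Lemma~\ref{lemwick} then gives $\tilde\omega(ca)=(\omega_0\otimes\phi)(e^D(ca))$. The terms of order at least two in~$D$ add up to at most~$\eta^2$. Let $\mathbb E=\omega\otimes\id$ be the partial expectation, a contraction which preserves supports and parity. The terms of order zero and one are
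\[ \phi(\mathbb Ec\:\mathbb Ea)+\sum\nolimits_{\mu,\nu}2P_{\mu\nu}\:\phi\big(\mathbb E(\partial_\mu c)\:\mathbb E(\partial_\nu a)\big)\,. \]
We factorize each expectation using Definition~\ref{defins}, noting that $\phi(\mathbb Ec)=0$. In both cases we conclude that, for some~$q$,
\[ |R(c,a)|\leq\rho_r(x-y):=2\,\eta_r(x-y)^2+C\,r^q\,\la x-y\ra^{-d-1}\,. \]
The norm $\|\rho_r\|_{\ell^1}$ grows at most polynomially in~$r$.

In general, we write $c$ and $a$ as telescoping sums of their truncations. By~\eqref{trunc}, the claim holds with $\rho=C\sum_{r,r'\geq1}(rr')^{-p}\rho_{\max(r,r')}$, which is summable for large~$p$.
\end{proof}

\section{The Classification of Metals} \label{sec4}
We first describe the invariant. Given two metals, we call $z\in F$ and $z'\in F'$ \emph{related}, and write $z\sim z'$, if the co-oriented surfaces near these points are translates of each other. This means that there is a diffeomorphism $\kappa$ between neighborhoods with $\kappa(z)=z'$, such that $\iota-\iota'\circ\kappa$ is constant and $n'\circ\kappa=n$. For $F'=F$, this is an equivalence relation on~$F$.

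Let $F_0$ be the open set of those $z\in F$ for which $dn(z)$ is invertible and $n(z)$ is a regular value of~$n'$. The first condition holds on a dense open set by analyticity. Sard's theorem then shows that $F_0$ is dense.

\begin{Lemma} \label{lemZ}
The set $Z$ of related pairs is a compact submanifold of $F\times F'$, and its projections to $F$ and $F'$ are local diffeomorphisms. On~$Z$, the difference $\iota(z)-\iota'(z')$ takes finitely many values.
\end{Lemma}
\begin{proof}
Let $Z_q$ be the part of $Z$ where the difference equals~$q$, and let $(z,z')$ lie in its closure. Then $\iota$ and $\iota'+q$ embed neighborhoods of $z$ and $z'$ as the graphs of two analytic functions over the same ball in~$n(z)^\perp$. These functions agree on an open subset, hence everywhere. Thus $Z_q$ is closed, and it is locally the graph of a diffeomorphism. In particular, its image in~$F$ is a union of components.

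Now choose a point $z\in F_0$ in each component of~$F$. For each of them, the equation $n'(z')=n(z)$ has finitely many solutions. Every non-empty $Z_q$ contains one of the resulting pairs, so only finitely many $q$ occur.
\end{proof}

\begin{Def}
An operator $V:\F'\to\F$ is {\bf geometric} if
\begin{equation} \label{geom}
(V\psi)(z)=\sum_{z'\sim z}v(z,z')\,\psi(z')\,,
\end{equation}
where $v(z,z'):E'_{z'}\to E_z$ is smooth on~$Z$. A real, unitary, geometric operator is called a {\bf congruence}.
\end{Def}
\noindent For each $z\in F$, a geometric operator defines a finite matrix
\[ V[z]\::\:\bigoplus\nolimits_{z'\sim z}E'_{z'}\longrightarrow\bigoplus\nolimits_{\tilde z\sim z}E_{\tilde z}\,. \]
By Lemma~\ref{lemZ} it depends smoothly on~$z$. The assignment is compatible with products and, since translations preserve surface measure, with adjoints. We denote the dimension of the right side by $\mult(z)$. If a congruence exists, then every point of either surface is related to a point of the other, and the multiplicities agree.

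\begin{Thm} \label{thmclass}
For two metals $\omega$ and $\omega'$, the following statements are equivalent.
\begin{itemize}
\item[(i)] The metals are equivalent in the sense of Definition~\ref{defins}.
\item[(ii)] There is a congruence $V:\F'\to\F$.
\item[(iii)] There are pure quasi-free insulators $\phi,\phi'$ such that, after relabeling the generators at each site, $\omega'\otimes\phi'$ evolves into $\omega\otimes\phi$ in finite time under a quadratic Hamiltonian with rapidly decaying coefficients.
\end{itemize}
\end{Thm}
\begin{proof}
Clearly (iii) implies~(i). The implication from (ii) to (iii) is Proposition~\ref{prpflow}.

Assume~(i). By Proposition~\ref{prpT} and Lemmas~\ref{lemV} and~\ref{lemgeo} below, there is a unique geometric operator $V(\alpha)$ with $\gamma\,T(\alpha)=V(\alpha)\,\gamma'$. It is real because $T(\alpha)$ is. Combining the last statements of Proposition~\ref{prpT} and Lemma~\ref{lemV}, we obtain
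\begin{equation} \label{functor}
V(\alpha\beta)=V(\alpha)\,V(\beta)\,,\qquad V(\alpha^{-1})=V(\alpha)^*\,,\qquad V(\id)=1\,.
\end{equation}
Hence $V(\alpha)$ is unitary.
\end{proof}

\begin{Remark}[\bf Fermi pockets] \em
Suppose that all components are pockets. Two pockets which contain related points are translates of each other, and the translation is unique. The involution $z\mapsto\bar z$ exchanges outward and inward normals. For each closed hypersurface $\Sigma\subset\R^d$, considered up to translation, let $E_\Sigma$ be the direct sum of the bundles over the outward oriented components of shape~$\Sigma$. An electron pocket $\Sigma$ contributes to $E_\Sigma$, and a hole pocket $\Sigma$ contributes to~$E_{-\Sigma}$. A congruence is the same as a family of unitary bundle isomorphisms $E'_\Sigma\to E_\Sigma$.

Thus for $d=2$ the complete invariant is the list of shapes with their multiplicities. For $d=3$ one must add one Chern number for each shape. For example, two Fermi seas of the nearest-neighbor model on the square lattice, both away from half filling, are equivalent exactly when their fillings are equal or add up to one.

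For a single non-degenerate pocket in the plane, the congruences of a metal with itself form the loop group of~$U(1)$. This group was identified in~\cite{ETS} as the emergent symmetry of a Fermi liquid. By~\eqref{functor}, every local automorphism which preserves the Fermi sea acts through it. \QEDrem
\end{Remark}

We turn to the two lemmas used above. The first recovers the restriction to the Fermi surface from the slow decay of~$Pf$, in the spirit of~\cite{AH}.

\begin{Lemma} \label{lemV}
Let $T:\HH'\to\HH$ be local with $PT=TP'$. Then there is a unique bounded operator $V_T$ with $\gamma\,T=V_T\,\gamma'$ on rapidly decreasing sequences. It satisfies
\[ V_{T^*}=V_T^*\qquad\text{and}\qquad n_i\,V_T=V_T\,n'_i\quad(i=1,\dots,d)\,. \]
If $PT$ is summable, then $V_T=0$.
\end{Lemma}
\begin{proof}
Fix a unit vector $\xi\in\R^d$. For an operator~$A$, set $A_\eps=e^{-i\eps\xi\cdot x}Ae^{i\eps\xi\cdot x}$. By Schur's test, $\|A_\eps-A\|$ tends to zero if $A$ is summable and is $O(\eps)$ if $A$ is local. Let $\Delta=P_\eps-P$, and define $\Delta'$ likewise. From $P_\eps T_\eps=T_\eps P'_\eps$ we obtain, in operator norm,
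\begin{equation} \label{DT}
\Delta\,T=T\,\Delta'+O(\eps)\,.
\end{equation}

The symbol of $\Delta$ is $P(k+\eps\xi)-P(k)$. The shift of $k$ changes the coordinate $t$ to $t_\eps=t+\eps\,\xi\cdot n+O(\eps^2)$. Hence by~\eqref{Pdecomp},
\[ \Delta=I\,\big(\Theta(t_\eps)-\Theta(t)\big)\,I^*+O(\eps)\,. \]
Up to a set of measure $O(\eps^2)$, the function in brackets equals $\sgn(\xi\cdot n)$ on a strip of width $\eps|\xi\cdot n|$ along~$F$ and vanishes elsewhere. For $f,g\in\Sch$, it follows that $\|\Delta f\|=O(\eps^{1/2})$ and
\begin{equation} \label{limits}
\lim_{\eps\searrow0}\frac{\la f,\Delta^2g\ra}{\eps}=\big\la\gamma f,|\xi\cdot n|\,\gamma g\big\ra\,,\qquad
\lim_{\eps\searrow0}\frac{\la f,\Delta^3g\ra}{\eps}=\big\la\gamma f,(\xi\cdot n)\,\gamma g\big\ra\,.
\end{equation}

By~\eqref{DT} we have $\|\Delta Tg\|\leq\|T\|\,\|\Delta'g\|+O(\eps)$. We square this inequality, use the first limit and average over~$\xi$. The result is $\|\gamma Tg\|\leq\|T\|\,\|\gamma'g\|$. Since $\gamma'$ has dense range, this defines~$V_T$. The same applies to~$T^*$.

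Next, for $m=2,3$, repeated use of~\eqref{DT} gives
\[ \la\Delta f,\Delta^{m-1}Tg\ra=\la\Delta f,T\Delta'^{\,m-1}g\ra+O(\eps^{3/2})=\la\Delta'T^*f,\Delta'^{\,m-1}g\ra+O(\eps^{3/2})\,. \]
For $m=2$, the limit~\eqref{limits} yields $|\xi\cdot n|\,V_T=(V_{T^*})^*\,|\xi\cdot n'|$. Averaging over~$\xi$ shows that $V_T=(V_{T^*})^*$. For $m=3$, we then find $(\xi\cdot n)\,V_T=V_T\,(\xi\cdot n')$.

Finally, if $PT$ is summable, then $\Delta T=(PT)_\eps-PT+O(\eps)$ tends to zero in norm. Therefore
\[ \la f,\Delta^3Tg\ra=\la\Delta f,(\Delta T)\,\Delta'g\ra+O(\eps^{3/2})=o(\eps)\,. \]
Thus $(\xi\cdot n)\,V_T=0$ for all $\xi$, and so $V_T=0$.
\end{proof}

\begin{Lemma} \label{lemgeo}
The operator $V=V_T$ of the previous lemma is geometric.
\end{Lemma}
\begin{proof}
Since $T$ preserves rapid decay, $V$ maps smooth sections to smooth sections. Fix $z_0\in F_0$. For $z$ near~$z_0$, the solutions of $n'(z')=n(z)$ are finitely many distinct points $\kappa_1(z),\dots,\kappa_r(z)$, which depend smoothly on~$z$.

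Suppose that a smooth section $\psi$ vanishes at all these points. Near each of them, $d-1$ of the functions $n'_i-n_i(z)$ are coordinates. Elsewhere these functions have no common zero. By Taylor's formula and a partition of unity, $\psi=\sum_i(n'_i-n_i(z))\,\psi_i$ with smooth~$\psi_i$. Then $V\psi=\sum_i(n_i-n_i(z))\,V\psi_i$ vanishes at~$z$. It follows that for every smooth~$\psi$,
\[ (V\psi)(z)=\sum\nolimits_jv_j(z)\,\psi(\kappa_j(z))\,. \]
Testing with sections supported near one point $\kappa_j(z_0)$, we see that the $v_j$ are smooth.

Let $\psi=\gamma'f$ be such a section, and let $\tau_x$ denote the translation by $x\in\Z^d$. Because $T$ is local, the sequences $\tau_{-x}T\tau_xf$ form a bounded family in~$\Sch$. Their restrictions to the Fermi surface are thus bounded in~$C^1$, uniformly in~$x$. Near $z_0$, these restrictions are
\[ e^{ix\cdot(\iota(z)-\iota'(\kappa_j(z)))}\:v_j(z)\,\psi(\kappa_j(z))\,. \]
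The derivatives remain bounded for all~$x$ only if $\iota-\iota'\circ\kappa_j$ is locally constant on the open set $\{v_j\neq0\}$. On this set, $z\sim\kappa_j(z)$. This proves~\eqref{geom} for $z\in F_0$.

Now let $z_0\in F$ be arbitrary. By Lemma~\ref{lemZ}, the part of $Z$ over a neighborhood of $z_0$ consists of finitely many disjoint graphs. Applying $V$ to local frames supported near one of the points related to~$z_0$, we extend $v$ smoothly to the corresponding graph. Since $F_0$ is dense, \eqref{geom} holds everywhere by continuity.
\end{proof}

\section{The Unitary Flow Between Congruent Metals} \label{sec5}
In this section we construct an equivalence from a congruence. If a metal is stacked with the one obtained by exchanging occupied and empty waves, the two Fermi surfaces can be gapped out against each other, as in the Peierls mechanism. We do this with two congruent metals and one common partner, and we rotate one choice into the other.

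\begin{Prp} \label{prpflow}
In Theorem~\ref{thmclass}, statement {\rm(ii)} implies {\rm(iii)}.
\end{Prp}
\begin{proof}
We choose a common small~$\delta$. We identify $E_z$ with $\Ran\Pi(z,t)$ by the unitary map
\[ \Pi(z,t)\,\big(\Pi(z,0)\,\Pi(z,t)\,\Pi(z,0)\big)^{-1/2}\,\Big|_{E_z} \]
(see~\cite[\S I.4.6]{kato}), and likewise for the second metal. These identifications respect the conjugation $\bar\psi(z,t)=\overline{\psi(\bar z,-t)}$. The Jacobians of $k(z,t)$ and $k'(z',t)$ agree if $z\sim z'$. Hence $V$, acting for each fixed~$t$, becomes a real unitary operator from $L^2(\NN',E')$ to $\mathcal L=L^2(\NN,E)$.

On $\HH'\oplus\HH\oplus\HH$ we consider
\[ J_0=J'\oplus J\oplus(-J)\,,\qquad\text{where}\quad J=2P-1\,,\quad J'=2P'-1\,. \]
The real isometry $W=I'V^*\oplus I\oplus I$, defined on $\mathcal L\otimes\C^3$, satisfies
\[ J_0\,W=W\,G_0(t)\qquad\text{with}\qquad G_0(t)=\sgn(t)\,\mathrm{diag}(1,1,-1)\,. \]
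If $g(t)$ is a smooth $3\times3$ matrix with compact support in $(-\delta,\delta)$, then $WgW^*$ is local. Indeed, by Lemma~\ref{lemZ} and~\eqref{geom}, it acts in momentum space as a finite sum of shifts, each multiplied by a smooth matrix function.

Choose a smooth odd function $\vartheta$ with $\vartheta(t)=\pi/2$ for $t\geq\delta/3$, and set
\[ G_1=\begin{pmatrix}\sgn t&0&0\\0&\sin\vartheta&i\cos\vartheta\\0&-i\cos\vartheta&-\sin\vartheta\end{pmatrix},\qquad
G_2=\begin{pmatrix}\sin\vartheta&0&i\cos\vartheta\\0&\sgn t&0\\-i\cos\vartheta&0&-\sin\vartheta\end{pmatrix}. \]
These matrices are self-adjoint involutions with $\overline{G_j(-t)}=-G_j(t)$. Therefore the operators $J_j=J_0+W(G_j-G_0)W^*$ are self-adjoint involutions with $\overline{J_j}=-J_j$, and they define pure quasi-free states.

The operator $J_1$ is the direct sum of $J'$ and an operator on the last two summands. The latter is local: its off-diagonal entries involve $\cos\vartheta\in C_0^\infty$, and its diagonal entries are, up to sign,
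\[ J+I(\sin\vartheta-\sgn)I^*=2P_{\mathrm{reg}}-1+I\big(\chi+(\chi-1)\sgn+\sin\vartheta\big)I^*\,, \]
where the function in brackets is smooth with compact support. Thus $J_1$ describes $\omega'\otimes\phi'$ with a quasi-free insulator~$\phi'$. In the same way, $J_2$ describes $\omega$ on the second summand, stacked with a quasi-free insulator.

Finally, let $\chi$ be real, even and equal to one for $|t|\leq\delta/3$. The operator
\[ \Lambda=\frac\pi2\:W\,\chi(t)\begin{pmatrix}0&1&0\\-1&0&0\\0&0&0\end{pmatrix}W^* \]
is real, antisymmetric and local, and $e^{\pm\Lambda}$ is local as well. For $|t|\leq\delta/3$, the corresponding rotation by $\pi/2$ transforms $G_1$ into~$G_2$. For $|t|\geq\delta/3$ we have $G_1=G_2=G_0$, which commutes with the rotation. Hence $e^\Lambda J_1e^{-\Lambda}=J_2$. The flow $B(f)\mapsto B(e^{\tau\Lambda}f)$ is the required evolution.
\end{proof}

\section{The Obstruction to Branching} \label{sec6}
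In our notation, $\omega$ is an $s$-source fixed point if $\omega^{[2]}$ is obtained from $\omega^{\otimes s}$ and a product state by a quasi-local unitary. The classification rules this out.

\begin{Corollary} \label{corsource}
Let $\omega$ be a metal. For no $\ell\geq2$ and $s\geq1$ is $\omega^{[\ell]}$ equivalent to~$\omega^{\otimes s}$.
\end{Corollary}
\begin{proof}
Related points have the same Gauss curvature. By Theorem~\ref{thmclass}, the maximum of its absolute value is therefore an invariant. This maximum is positive. It is unchanged by taking tensor powers, whereas blocking multiplies it by~$\ell^{1-d}$.
\end{proof}

\begin{Remark}[\bf Finite lattices] \em
The definition in~\cite{SM1} refers to finite lattices, with locality bounds independent of the size. By~\eqref{trunc}, the sets $\{\|a\|_{x,1}\leq C\}$ are relatively compact in norm. Along a subsequence of sizes, the images of all generators under the transformations and under their inverses thus converge, and the limits define a local isomorphism. Hence Corollary~\ref{corsource} applies to every sequence of finite volume ground states which converges locally to~$\omega$. \QEDrem
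\end{Remark}

One might still hope for a branching in which the branches differ from each other and from the original state, for example by describing different patches of the Fermi surface. We now exclude this too. Call two components of~$F$ \emph{linked} if one contains a point $z$ such that $z$ or $\bar z$ is related to a point of the other. By Lemma~\ref{lemZ}, this is an equivalence relation. We choose one point $z$ in each class and set
\begin{equation} \label{s0}
s_0(\omega)=\sum\mult(z)\,.
\end{equation}
This number is unchanged by blocking and by adding empty modes. If the Fermi surface of a hopping Hamiltonian consists of pockets, then $s_0$ is the number of pockets, counted with their degeneracy.

\begin{Thm} \label{thmbranch}
Let $\omega$ be a metal and $\ell\geq1$. Suppose that
\[ \omega^{[\ell]}\circ\alpha=\phi_1\otimes\cdots\otimes\phi_s\,, \]
where $\alpha$ is a local isomorphism and the $\phi_j$ are arbitrary states of lattice systems~$\A_j$. Then all but at most $s_0(\omega)$ of the $\phi_j$ are insulators.
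\end{Thm}
\noindent Finitely many renormalization steps compose to a single blocking followed by a local isomorphism. Thus the bound applies to the total number of branches at any depth.

\begin{proof}
We may assume that $\ell=1$, and we use $\alpha$ to regard the $\A_j$ as subalgebras of~$\A$. Let $\theta_j$ be the parity automorphism of the $j$-th factor. On $\A\otimes\A$, let $\sigma_j$ exchange the two copies of~$\A_j$. (Conjugated swaps on a doubled system are a standard tool for cellular automata~\cite{ANW}.) These are local involutions which preserve $\omega$ and $\omega\otimes\omega$, respectively. We will use~\eqref{functor} together with the identity $V(\beta\otimes\beta')=V(\beta)\oplus V(\beta')$, which follows from~\eqref{Tdef}.

The operators $e_j=\frac12(1-V(\theta_j))$ are real geometric orthogonal projectors on~$\F$. The automorphism $\sigma_j$ conjugates $\theta_j\otimes\id$ into $\id\otimes\theta_j$ and commutes with $\theta_i\otimes\id$ for $i\neq j$. Hence $S_j=V(\sigma_j)$ satisfies
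\begin{equation} \label{Se}
S_j\,(e_j\oplus0)\,S_j^{-1}=0\oplus e_j\,,\qquad S_j\,(e_i\oplus0)\,S_j^{-1}=e_i\oplus0\,.
\end{equation}
Multiplying these relations, we obtain $e_ie_j=0$. The rank of $e_j[z]$ is locally constant, and it is the same at related and at conjugate points. Thus every non-zero $e_j$ has positive rank at one of the points chosen in~\eqref{s0}. By orthogonality, at most $s_0$ of the $e_j$ are non-zero.

Suppose that $e_j=0$. By~\eqref{Se}, the operator $S_j$ then commutes with all $V(\theta_i)\oplus1$, and hence with their product $(-1)\oplus1$. Therefore $S_j=U\oplus U'$ with $U^2=U'^{\,2}=1$. Now consider three copies of the system. The transpositions $(12)$ and $(23)$ of the copies of~$\A_j$ are represented by $U\oplus U'\oplus1$ and $1\oplus U\oplus U'$. The cube of their product is the identity, so that $U^3=U'^{\,3}=1$. We conclude that $S_j=1$.

For almost local $c,a\in\A_j$ we have
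\[ \phi_j(ca)-\phi_j(c)\,\phi_j(a)=(\omega\otimes\omega)\big((c\otimes1)\,(a\otimes1-1\otimes a)\big)\,, \]
and the last factor changes sign under~$\sigma_j$. By~\eqref{cont} and the next lemma, applied to the metal $\omega\otimes\omega$, the state $\phi_j$ is an insulator.
\end{proof}

\begin{Lemma} \label{lemflat}
Let $\omega$ be a metal and $\sigma$ a local automorphism with $\omega\circ\sigma=\omega$ and $V(\sigma)=1$. Then for every $K$ there are $C,p$ such that
\[ |\omega(ca)|\leq C\,\la x-y\ra^{-K}\,\|c\|_{x,p}\,\|a\|_{y,p} \]
for all almost local $c$ and $a$ with $\sigma(a)=-a$.
\end{Lemma}
\begin{proof}
Note that $\omega(a)=0$. Set $\Xi_l=P^{\otimes l}a_l$, and let $j_l$ be the order of vanishing of $a_l$ on the Fermi surface, as defined in Appendix~\ref{appA}.

Let $L$ be large and $r=L^\eps$ with $0<\eps\leq1/(4d)$. Suppose that $\|c\|\leq1$ and that $c$ is supported in a fixed number of balls of radius~$r$, whose distances from the origin and from each other are of order~$L$. We apply~\eqref{wick2} to $c$ and the truncation $a^{[r]}$ around the origin. By~\eqref{Pdecay}, we have $\eta\leq Cr^{2d}/L\leq CL^{-1/2}$. By~\eqref{trunc}, truncation changes $a$ in norm, and each $a_l$ in $\ell^1$, by less than any power of~$1/L$. Thus for every~$M$,
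\begin{equation} \label{expand}
\omega(ca)=\sum_{l=1}^M\frac{\pm2^l}{l!}\,(c_l,\Xi_l)+O(L^{-M/2})\,,
\end{equation}
where the constant is bounded by a multiple of some norm~$\|a\|_{0,p}$.

It suffices to show that $j_l=\infty$ for all $l\geq1$. Indeed, this property is invariant under translations of~$a$, so we may then assume that $y=0$. We take $L=|x|$ and truncate $c$ around~$x$. By Lemma~\ref{lemfar}~(i), each of the terms in~\eqref{expand} is $O(L^{-K})$, with a constant controlled by a norm of~$a$. Choosing $M=2K$ gives the claim.

Assume on the contrary that one of the numbers $\lambda_l=l(d+1)/2+j_l$, $l\geq1$, is finite. Choose $m\geq1$ which minimizes $\lambda_m-m/4$, and fix $M>2\lambda_m$. Lemma~\ref{lemfar}~(ii) provides distinct regular vectors $y_1,\dots,y_m$ for which the leading term $u$ of~$\Xi_m$ is non-zero. The function $u$ is almost periodic. Hence for each~$L$ there are indices $\mu_i$, with sites at bounded distance from~$Ly_i$, such that $|u(\mu_1,\dots,\mu_m)|$ is bounded away from zero. We claim that
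\begin{equation} \label{claim}
\omega\big(\sigma(b_{\mu_1}\cdots b_{\mu_m})\,a\big)=\pm2^m\,L^{-\lambda_m}\,\big(u(\mu_1,\dots,\mu_m)+o(1)\big)\,,
\end{equation}
with a sign depending only on~$m$. The proof will use only that $\sigma$ is local with $V(\sigma)=1$, so the same formula holds with $\sigma$ replaced by the identity. But the two left sides are negatives of each other, because $\sigma$ preserves $\omega$ and $\sigma(a)=-a$. This is a contradiction.

To prove~\eqref{claim}, let $c^{(i)}$ be the truncation of $\sigma(b_{\mu_i})$ to the ball of radius $r$ around its site, and apply~\eqref{expand} to $c=c^{(1)}\cdots c^{(m)}$. The kernel $c_l(\nu_1,\dots,\nu_l)$ vanishes unless every $\nu_i$ lies in one of the balls. There, Lemma~\ref{lemfar} gives $\Xi_l=O(r^CL^{-\lambda_l})$, where $C$ denotes constants independent of~$\eps$. (If $\lambda_l=\infty$, this holds with any exponent.) Up to a sign, $c_l$ is the expectation of a product with one factor in each ball. A ball containing none of the~$\nu_i$ carries an odd factor. If there are $q$ such balls, then $c_l=O(r^CL^{-q/2})$ by~\eqref{wickm}. We distinguish three cases.
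\begin{itemize}
\item[(a)] If $l>m$, then $\lambda_l\geq\lambda_m+1/4$ by the choice of~$m$.
\item[(b)] If $l<m$, then $q\geq m-l$ and $\lambda_l+q/2\geq\lambda_m+(m-l)/4$.
\item[(c)] If $l=m$ and some ball is missed, then $q\geq1$.
\end{itemize}
In each case the contribution is $O(r^CL^{-\lambda_m-1/4})$, which is $o(L^{-\lambda_m})$ for small~$\eps$.

There remain the terms with $l=m$ and one index in each ball. By antisymmetry, the $m!$ orderings contribute equally. If $\nu_i$ lies in the $i$-th ball, then by~\eqref{wickm},
\[ c_m(\nu_1,\dots,\nu_m)=\omega\big(\partial_{\nu_1}c^{(1)}\cdots\partial_{\nu_m}c^{(m)}\big)=\prod\nolimits_iT(\sigma)_{\nu_i\mu_i}+O(r^C/L)\,. \]
Inserting the asymptotics of $\Xi_m$, we find that the left side of~\eqref{claim} equals
\[ \pm2^m\,L^{-\lambda_m}\,\Big(\sum\nolimits_{\nu_1,\dots,\nu_m}u(\nu_1,\dots,\nu_m)\prod\nolimits_iT(\sigma)_{\nu_i\mu_i}+o(1)\Big)\,. \]
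Now $u$ is a finite sum of tensor products of waves $w(x)=e^{i\iota(z)\cdot x}v$ with $v\in E_z$. For such a wave, $\sum_\nu\overline{w_\nu}\,f_\nu=\la v,(\gamma f)(z)\ra$. Since $\gamma\,T(\sigma)=\gamma$ and $T(\sigma)$ is real, it follows that $\sum_\nu w_\nu\,T(\sigma)_{\nu\mu}=w_\mu$. This proves~\eqref{claim}.
\end{proof}

\appendix
\section{The Far Field of the Fermi Projector} \label{appA}
Let $g$ be a rapidly decreasing function on $(\Z^d)^l$ with values in $(\C^N)^{\otimes l}$. On $\NN^l$ we define the smooth function
\[ A(z,t)=\Big(\bigotimes\nolimits_i\Pi(z_i,t_i)\Big)\:\hat g\big(k(z_1,t_1),\dots,k(z_l,t_l)\big)\,. \]
The \emph{order of vanishing} of~$g$ on the Fermi surface is the least $j=|\alpha|$ among the multi-indices for which $\partial_t^\alpha A(\cdot,0)$ is not identically zero. If there is no such multi-index, we set $j=\infty$. A vector $y\in\R^d\setminus\{0\}$ is \emph{regular} if both $\pm y/|y|$ are regular values of~$n$. By the argument given for~$F_0$, the points $z$ for which $n(z)$ is regular are dense in~$F$.

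\begin{Lemma} \label{lemfar}
\begin{itemize}
\item[(i)] If $j=\infty$, then $|P^{\otimes l}g(x)|\leq C_K\,(\min_i\la x_i\ra)^{-K}$ for all~$K$. The constant $C_K$ is bounded by a Schwartz seminorm of~$g$.
\item[(ii)] Let $j<\infty$ and $\lambda=l(d+1)/2+j$, and let $y_1,\dots,y_l$ be regular. Then there is a finite sum $u$ of tensor products of waves $e^{i\iota(z_i)\cdot x_i}v_i$ with $v_i\in E_{z_i}$, such that for all $x$ and all $L\geq1$,
\[ P^{\otimes l}g(x)=L^{-\lambda}\,\Big(u(x)+O\big(L^{-1}\la x-Ly\ra^C\big)\Big)\,. \]
The $y_i$ can be chosen distinct and such that $u\neq0$.
\end{itemize}
\end{Lemma}
\begin{proof}
We insert~\eqref{Pdecomp} in each variable. A term with $P_{\mathrm{reg}}$ in the $i$-th variable decreases rapidly in~$x_i$, uniformly in the other variables. It is negligible in both parts; for~(ii) we use that $\la x_i\ra^{-K}\leq CL^{-K}\la x-Ly\ra^K$. What remains is
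\begin{equation} \label{osc}
\int_{(F\times[0,\delta))^l}e^{i\sum k(z_i,t_i)\cdot x_i}\:A(z,t)\:\prod\nolimits_i\chi(t_i)\,,
\end{equation}
integrated with the pulled back measure.

(i) By Taylor's formula, $A=\sum_{|\alpha|=lK}t^\alpha A_\alpha$ with smooth~$A_\alpha$. In each term, $\alpha_i\geq K$ for some~$i$. The function $\Theta(t_i)\,t_i^{\alpha_i}$ has $K$ bounded derivatives, so we can integrate by parts $K$ times in the $i$-th momentum.

(ii) We use a partition of unity and local lifts of~$\iota$ to~$\R^d$. The factor $e^{ik\cdot(x-Ly)}$ is included in the amplitude. Each derivative of the amplitude is then bounded by a power of $\la x-Ly\ra$, and the phase is $L\sum_i(\iota(z_i)+t_in(z_i))\cdot y_i$. The function $\iota\cdot y_i$ is stationary exactly where $n$ is parallel to~$\pm y_i$. Since $y_i$ is regular, these points are non-degenerate and finite in number.

If the support of~$\chi$ is small, the patches on which some $\iota\cdot y_i$ has no stationary point are negligible, by integration by parts in~$z_i$. On the other patches, all $n(z_i)\cdot y_i$ are non-zero. There we integrate by parts in each $t_i$, according to
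\[ \int_0^\infty e^{i\varpi t}\,\psi(t)\,dt\;\sim\;\sum_{a\geq0}\Big(\frac i\varpi\Big)^{a+1}\psi^{(a)}(0)\,. \]
The boundary terms of total order less than~$j$ vanish. In those of order~$j$, all derivatives must fall on~$A$. The stationary phase formula in~$z$, with its remainder bound by finitely many derivatives of the amplitude~\cite[Theorem~7.7.5]{hormander}, contributes another factor $L^{-l(d-1)/2}$. This gives the expansion, with
\[ u(x)=\sum_zc(z,y)\:e^{i\sum\iota(z_i)\cdot x_i}\sum_{|\alpha|=j}\:\prod\nolimits_i\big(n(z_i)\cdot y_i\big)^{-\alpha_i}\:\partial_t^\alpha A(z,0)\,. \]
Here $z$ runs over the stationary points, and $c(z,y)\neq0$. Since all lower derivatives of~$A$ vanish, $\partial_t^\alpha A(z,0)$ lies in $\bigotimes_iE_{z_i}$.

By Definition~\ref{defmetal}~(b), terms with different~$z$ have different momenta or orthogonal polarizations, so they cannot cancel. Choose $z$ such that all $n(z_i)$ are regular and some $\partial_t^\alpha A(z,0)$ with $|\alpha|=j$ is non-zero. For $y_i=\varrho_i\,n(z_i)$, the inner sum at this point is a non-zero polynomial in the~$\varrho_i^{-1}$. It is therefore non-zero for suitable distinct $\varrho_i>0$.
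\end{proof}

\end{document}
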